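# Tensor products of convergent cohomological field theories in all genera

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kaufmann proved that the tensor product of two convergent formal Frobenius manifolds is convergent. We extend this to cohomological field theories in all genera, with a domain of convergence independent of the genus. We assume no semisimplicity, Euler field or unit. The extension holds whenever one of the two state spaces is purely even, and it fails in genus one for every other pair of state spaces. The proof rests on a linear system of differential equations satisfied in every positive genus by every cohomological field theory.

## 1. Introduction

### 1.1 Setting

We work over $\mathbb C$ and write $\pi$ for any map forgetting marked points. Fix $G\in\{0,1,\dots,\infty\}$. Let $H=H_0\oplus H_1$ be a finite-dimensional superspace with an even, nondegenerate, supersymmetric form $\eta$.

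A *cohomological field theory* (CohFT) of genus $\le G$ is a family of even $S_n$-equivariant maps
$$\Omega_{g,n}:H^{\otimes n}\to H^*(\overline M_{g,n}),\qquad g\le G,\quad 2g-2+n>0,$$
whose pullbacks under the gluing maps are given by contraction with $\eta^{-1}$ [KM]. It is *unital* if some $\mathbf 1\in H_0$ satisfies $\Omega_{g,n+1}(v\otimes\mathbf 1)=\pi^*\Omega_{g,n}(v)$ and $\Omega_{0,3}(a\otimes b\otimes\mathbf 1)=\eta(a,b)$. The tensor product $\Omega'\otimes\Omega''$ on $H'\otimes H''$ is defined by the cup product.

For a formal variable $t\in H_0$ and a class $\gamma\in H^*(\overline M_{g,n})$, put
$$\Omega^t_{g,n}(v)=\sum_{m\ge0}\frac1{m!}\,\pi_*\Omega_{g,n+m}(v\otimes t^{\otimes m}),\qquad \langle\gamma;v\rangle_g=\int_{\overline M_{g,n}}\gamma\,\Omega^t_{g,n}(v).$$
We call the power series $\langle\gamma;v\rangle_g$ *correlators*. The *primary* correlators $\langle 1;v\rangle_g$ are the derivatives of the genus-$g$ potential. The Frobenius product is defined by $\eta(a\circ_t b,c)=\langle1;a\otimes b\otimes c\rangle_0$.

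**Definition.** Let $Y\subset H_0$ be a germ of complex submanifold through $0$. We say that $\Omega$ *converges along $Y$* if the restrictions to $Y$ of all correlators converge on one common neighbourhood of $0$. It is *convergent* if it converges along $H_0$.

For $G=0$, a CohFT is a formal Frobenius manifold, and this is convergence of its potential. In positive genus the potentials of the factors do not determine the potential of the product (see §6.3). This is why the definition involves all classes $\gamma$.

### 1.2 Previous results

- Kaufmann [K] proved that the tensor product preserves convergence for $G=0$. He used this to construct the tensor product of analytic Frobenius manifolds.
- In genus zero, convergence propagates from a submanifold whose tangent space generates the algebra. This goes back to Hertling–Manin [HM]; see also Iritani [I1].
- In higher genus, Coates–Iritani [CI] proved that genus-zero convergence and generic semisimplicity imply convergence of all Gromov–Witten potentials. They use the Givental–Teleman classification [Te]. Together with [K], this handles products of generically semisimple Gromov–Witten theories. Cotti [Co] proved genus-zero convergence for semisimple homogeneous theories.
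- Iritani [I2] recently proved convergence in each genus for GKM varieties, by localization.
- Without semisimplicity, Getzler [Ge] and Wennink [W] proved reconstruction theorems in genus one and two. These are recursions for the invariants, not convergence statements.

I know of no previous general convergence theorem for non-semisimple CohFTs in higher genus.

### 1.3 New results

**Theorem 1.** Let $\Omega'$ and $\Omega''$ be convergent CohFTs of genus $\le G$ on $H'$ and $H''$.

(a) The genus-zero part of $\Omega'\otimes\Omega''$ is convergent.

(b) The whole theory $\Omega'\otimes\Omega''$ converges along $H'_0\otimes H''_0$. In particular, it is convergent if $H'$ or $H''$ is purely even.

(c) If $G\ge1$, $H'_1\ne0$ and $H''_1\neq0$, there are convergent CohFTs on $H'$ and $H''$ whose tensor product has a divergent genus-one potential.

Thus **the tensor product preserves convergence on a given pair of state spaces if and only if $G=0$, $H'_1=0$ or $H''_1=0$.**

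Part (a) is Kaufmann's theorem, which we reprove on the way. Parts (b) and (c) are new. The neighbourhood in (b) depends only on the genus-zero parts and on the neighbourhoods where the factors converge.

Part (b) follows from a more general statement. Call a subspace $S\subset H_0$ *closed* if
$$\Omega_{0,n+1}(s_1\otimes\dots\otimes s_n\otimes v)=0\quad\text{whenever all } s_i\in S \text{ and } \eta(S,v)=0.$$
For example, $H_0$ is closed. A closed subspace is a subalgebra for $\circ_t$ when $t\in S$. Subalgebras need not contain a unit.

**Theorem 2.** Let $S$ be closed, and let $Y\subset S$ be a germ of submanifold through $0$ such that $T_0Y$ generates the algebra $(S,\circ_0)$. Suppose that $\Omega$ converges along $Y$. If $S\ne H_0$, suppose also that the genus-zero part converges along $S$. Then $\Omega$ converges along $S$.

Section 7 gives three consequences:

- Kaufmann's global tensor product extends to all genera.
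- A unital homogeneous CohFT converges if its Euler field generates the even algebra.
- The primary Gromov–Witten potentials of every Fano threefold converge in every genus.

### 1.4 Sources of the method

Taking the symbol of a tautological relation is Getzler's idea [Ge]. Wennink [W] extended it to $\psi$-classes, and suggested that a relation of degree $g+1$ on $2g+2$ points should be relevant in general genus. The relation we use, and its derivation from the theta divisor, appear in Tavakol [Ta]. The continuation argument in §5 is Zerner's (see [Hö, §9.4]). The constructions in §6.1 and §6.3 adapt those of Pandharipande–Zvonkine [PZ].

## 2. Standard facts

The classes $\Omega^t$ form a CohFT over $\mathbb C[[t]]$ (see [Te]). By the projection formula,
$$\partial_a\langle\gamma;v\rangle_g=\langle\pi^*\gamma;v\otimes a\rangle_g\qquad(a\in H_0).\tag{2.1}$$
If $\pi_i$ and $\pi_j$ forget two different markings, then
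$$\pi_{i*}\pi_j^*=\pi_j^*\pi_{i*},\qquad \pi_{i*}\pi_i^*=0.\tag{2.2}$$
The first identity holds because $\overline M_{g,n+2}$ maps birationally onto the fibre square of the universal curve over $\overline M_{g,n}$.

We also use the following facts.

**(F1)** The cohomology of $\overline M_{0,n}$ is spanned by boundary strata [Ke]. Hence it is even, and every genus-zero correlator is a polynomial in primary ones.

**(F2)** For fixed $g$, the primary correlators are linear combinations of derivatives of finitely many of them. Indeed, even insertions are derivatives by (2.1), and primary correlators are alternating in the odd insertions.

**(F3)** A class on $\overline M_{g,n}$ that vanishes on the complement of some boundary divisors is a sum of pushforwards along the corresponding gluing maps. This is [D, Cor. 8.2.8]; see also the appendix of [PZ].

Finally we need two forms of the Cauchy–Kovalevskaya theorem.

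**(CK1)** Suppose that a vector of formal series $w(x,y)$ satisfies $\partial_{y_i}w=\Psi_i(x,y,w,\partial_xw)$ for $i=1,\dots,l$, with each $\Psi_i$ holomorphic near the initial values. If $w(x,0)$ converges, then $w$ converges.

To see this, apply the usual theorem, and uniqueness of formal solutions, successively on $\{y_{i+1}=\dots=y_l=0\}$.

**(CK2)** Consider a linear system
$$\partial_{z_r}w=\sum_{m<r}A_m\partial_{z_m}w+Bw+c$$
with $A_m,B,c$ holomorphic near $p$. There is $\delta\in(0,1)$ with the following property, for all $q$ near $p$ and all small $\sigma>0$. Cauchy data on $\{z_r=z_r(q)\}$, holomorphic on the polydisc of radius $\sigma$ about $q$, give a unique solution holomorphic on the polydisc of radius $\delta\sigma$ about $q$.

To see this, rescale to $\sigma=1$. In the linear theorem, the domain then depends only on bounds for $A_m$ and $B$.

## 3. Genus zero

The following is essentially the argument of [HM].

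**Lemma 3.** Suppose that the genus-zero part of $\Omega$ converges along $Y\subset H_0$, and that $T_0Y\oplus H_1$ generates $(H,\circ_0)$. Then the genus-zero part is convergent.

*Proof.* Take holomorphic coordinates $(x,y)$ on $H_0$ with $Y=\{y=0\}$, and linear coordinates $\theta$ on $H_1$. The potential is a formal series in $(x,y)$ with values in the finite-dimensional Grassmann algebra $\Lambda$ on the $\theta_j$. Let $\Gamma$ be its Hessian in flat coordinates. For a vector field $V$, the matrix of $V\circ$ is $V\Gamma$, up to signs and raising an index.

Let $w$ list the components, in a basis of $\Lambda$, of all entries of all $\partial_{x_j}\Gamma$ and $\partial_{\theta_j}\Gamma$. By hypothesis, $w(x,0)$ converges.

Choose $\circ$-products of the fields $\partial_{x_j},\partial_{\theta_j}$ that form a basis of $H$ at the origin. By associativity, the flat components of these products, and their multiplication matrices, are polynomials in $w$ with coefficients holomorphic in $(x,y)$. The matrix of components is invertible over $\Lambda$ at $x=y=0$, because it is invertible modulo nilpotents.

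Expanding $\partial_{y_i}$ in this basis therefore gives
$$\partial_{y_i}\Gamma=\Phi_i(x,y,w),$$
with $\Phi_i$ holomorphic near $(0,0,w(0))$. Applying $\partial_{x_j}$ and $\partial_{\theta_j}$ gives a system for $w$ of the form (CK1). So $w$ converges, and hence so do all first derivatives of $\Gamma$. Now use (F1). ∎

## 4. Differential equations in positive genus

Fix a genus $g\ge1$, an integer $d\ge0$ and a closed subspace $S$. Restrict all correlators to $S$. Suppose that the genus-zero correlators are holomorphic on a connected neighbourhood $U\subset S$ of $0$.

For $\gamma\in H^k(\overline M_{g,n})$, put $\dim\gamma=3g-3+n-k/2$. We use the following notation.

- $A=\mathcal O(U)$, regarded as a subring of the formal power series on $S$.
- $\mathcal D_j$ is the space of differential operators of order $\le j$ with coefficients in $A$.
- $L$ is the $A$-algebra generated by the correlators of genus $<g$. It is stable under differentiation by (2.1).
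- $F$ is the $A$-span of the correlators $\langle\gamma;v\rangle_g$ with $n\ge1$ and $\dim\gamma\le d$.
- $\mathcal F_j=L+\mathcal D_jF$ for $j\ge0$, and $\mathcal F_{-1}=L$.

For $a\in S$, let $\partial_{a\circ a}$ denote the holomorphic vector field $t\mapsto a\circ_ta$ on $U$. The main result of this section is the following.

**Proposition 4.** For every $a\in S$ and every correlator $f=\langle\gamma;v\rangle_g$ with $n\geq 1$ and $\dim\gamma\le d$,
$$(\partial_{a\circ a})^{g+1}f\ \in\ \partial_a\mathcal F_g+\mathcal F_g .$$

### 4.1 Boundary terms and finiteness

Let $X$ be a set of markings, and let $I\subset X$ with $|I|\ge2$. Let $X/I$ be obtained by collapsing $I$ to one point $\bullet$. Write
$$\iota_I:\overline M_{g,X/I}\times\overline M_{0,I\sqcup\{*\}}\to\overline M_{g,X},\qquad D_I=\iota_{I*}1 .$$
Extend correlators $A$-linearly in the insertions. The gluing axiom gives
$$\langle\iota_{I*}(\alpha\otimes\beta);v\rangle_g=\langle\alpha;v_{X\setminus I}\otimes v_\bullet\rangle_g,\qquad \eta(v_\bullet,\cdot)=\pm\langle\beta;v_I\otimes\cdot\rangle_0 .\tag{4.1}$$
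Here the sign is a Koszul sign and $v_\bullet\in A\otimes H$. If $v_i\in S$ for all $i\in I$, then $v_\bullet\in A\otimes S$, because $S$ is closed.

All other gluing maps involve only genera $<g$. So the correlators of classes pushed forward along them lie in $L$. The complement of their images is the space $M^{rt}_{g,X}$ of curves with rational tails.

**Lemma 5.** There is a finite vector $u$ of correlators whose entries generate the $A$-module $\mathcal F_0/L$.

*Proof.* The space $M_{g,1}$ has real dimension $6g-4$. The fibres of $M_{g,n}\to M_{g,1}$ are configuration spaces of $n-1$ points in an open surface, so they have homotopy dimension at most $n-1$. Hence $H^k(M_{g,n})=0$ for $k>6g-5+n$.

Suppose $\dim\gamma\le d$ and $n\ge2d+2$. Then $\deg\gamma\ge6g-4+n$, so $\gamma$ vanishes on $M_{g,n}$. By (F3) and (4.1), $\langle\gamma;v\rangle_g$ is, modulo $L$, an $A$-combination of correlators with fewer markings and with classes of dimension $\le d$.

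So the correlators with $1\le n\le2d+1$ generate. They span a finite-dimensional space. ∎

### 4.2 Counting derivatives

Let $\emptyset\ne P\subset X$. A homogeneous class on $\overline M_{g,X}$ is *$P$-admissible* if it is a linear combination of classes $\mu\cdot\pi^*\gamma$, where $\mu$ is a monomial in the $\psi_i$ and $D_I$, and $\gamma\in H^*(\overline M_{g,P})$ has $\dim\gamma\le d$. An insertion $v=\bigotimes_{i\in X}v_i$ is *$P$-admissible* if $v_i\in S$ for all $i\notin P$.

Admissibility of classes is preserved by pullback, because
$$\pi_e^*\psi_i=\psi_i-D_{\{i,e\}},\qquad \pi_e^*D_I=D_I+D_{I\cup\{e\}} .$$

It is also preserved by restriction to the boundary. Let $P/I$ be the image of $P$ in $X/I$. If $\alpha$ is $P$-admissible, then
$$\iota_I^*\alpha=\sum\alpha'\otimes\beta,\quad\text{with each $\alpha'$ $(P/I)$-admissible and }\dim\alpha'\le\dim\alpha-1.\tag{4.2}$$
The dimension bound is automatic. For admissibility, we check each type of factor.

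- The class $\psi_i$ restricts to a $\psi$-class on one factor.
- For $J\ne I$, the class $D_J$ restricts to zero or to a divisor of the same kind on one factor. The class $D_I$ restricts to $-\psi_\bullet-\psi_*$.
- If $|I\cap P|\le1$, then $\pi^*\gamma$ restricts to $\pi^*\gamma\otimes1$. Otherwise it restricts to $(\pi\times\pi)^*\iota_{I\cap P}^*\gamma$, and the Künneth components of $\iota_{I\cap P}^*\gamma$ have dimension $\le d$.

Moreover, if $v$ is $P$-admissible, the new insertion in (4.1) is an $A$-combination of $(P/I)$-admissible insertions.

Put $\Delta_{ij}=\sum_{I\ni i,j}D_I$. This is the pullback of $D_{\{i,j\}}$ from $\overline M_{g,\{i,j\}}$.

**Lemma 6.** Let $\alpha$ and $v$ be $P$-admissible, with $\dim\alpha\le d+j$ for an integer $j\ge0$.

(i) We have $\langle\alpha;v\rangle_g\in\mathcal F_j$.

(ii) For $a\in S$ and two new markings $e,e'$,
$$\langle\Delta_{ee'}\pi^*\alpha;\,v\otimes a\otimes a\rangle_g\ \in\ \partial_{a\circ a}\langle\alpha;v\rangle_g+\mathcal F_j .$$

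*Proof.* (i) We use induction on $|X|$, and may assume $\alpha=\mu\,\pi^*\gamma$. If $\mu$ is divisible by some $D_I$, the claim follows from the projection formula, (4.2), (4.1) and the induction hypothesis.

Otherwise $\mu=\prod\psi_i^{k_i}$. If $\dim\alpha\le d$, the correlator lies in $F$ by definition. If $\dim\alpha>d$, then $j\ge1$ and $\sum k_i<|X\setminus P|$. So $k_e=0$ for some $e\notin P$.

Let $\alpha_0$ be the class given by the same formula on $\overline M_{g,X\setminus\{e\}}$. It has dimension $\le d+j-1$. The difference $\alpha-\pi_e^*\alpha_0$ is a sum of terms divisible by some $D_{\{i,e\}}$, and these have already been treated. By (2.1) and induction, the correlator of $\pi_e^*\alpha_0$ lies in $\partial_{v_e}\mathcal F_{j-1}\subset\mathcal F_j$.

(ii) Write $\Delta_{ee'}=\sum_{J\subset X}D_{J\cup\{e,e'\}}$. By (4.1) and (2.1), the term $J=\emptyset$ contributes exactly $\partial_{a\circ a}\langle\alpha;v\rangle_g$.

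If $|J|=1$, the restriction of $\pi^*\alpha$ to the divisor is $\alpha\otimes1$. If $|J|\ge2$, it is $(\mathrm{id}\times\pi)^*\iota_J^*\alpha$. In both cases its genus-$g$ components are admissible, of dimension $\le d+j$. By (4.1) and (i), these terms lie in $\mathcal F_j$. ∎

### 4.3 The relation

Let $X$ contain the markings $0,1,\dots,2g+2$. Let $K=\psi_0-\sum_{I\ni0}D_I$ be the pullback of $\psi_0$ from $\overline M_{g,\{0\}}$. For distinct $i,j\in\{1,\dots,2g+2\}$, put
$$b_{ij}=\Delta_{ij}-\Delta_{0i}-\Delta_{0j}-K .$$

**Lemma 7** (cf. [Ta]). On $M^{rt}_{g,X}$ we have
$$\sum_{\mathfrak p}\ \prod_{\{i,j\}\in\mathfrak p}b_{ij}=0,$$
where $\mathfrak p$ runs over the perfect matchings of $\{1,\dots,2g+2\}$.

*Proof.* Let $C\to B=M_{g,\{0\}}$ be the universal curve, with section $x_0$, and let $\mathcal J\to B$ be its Jacobian. Let $\ell$ be the first Chern class of the rigidified Poincaré bundle on $\mathcal J\times_B\mathcal J$. It is symmetric and biadditive.

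Choose the sign of $\ell$ so that its pullback under $(x_1,x_2)\mapsto(x_1-x_0,\,x_2-x_0)$ is
$$[x_1=x_2]-[x_0=x_1]-[x_0=x_2]-\psi_0 .$$
This is possible because the two line bundles agree on fibres, and both are trivial along $x_1=x_0$.

Let $\Theta$ be the restriction of $\ell$ to the diagonal. Multiplication by $2$ on $\mathcal J$ acts on $\Theta^{g+1}$ by $2^{2g+2}$. By the Leray spectral sequence, its eigenvalues on $H^*(\mathcal J)$ are among the $2^q$ with $q\le2g$. Hence $\Theta^{g+1}=0$.

For integers $k_1,\dots,k_{2g+2}$, pull back this identity along the map $M^{rt}_{g,X}\to\mathcal J$ given by $\sum k_i(x_i-x_0)$. We obtain
$$\Big(2\sum_{i<j}k_ik_jb_{ij}+\sum_ik_i^2c_i\Big)^{g+1}=0$$
for some classes $c_i$ independent of $k$. Take the coefficient of $k_1\cdots k_{2g+2}$. ∎

*Proof of Proposition 4.* Let $\gamma$ live on $\overline M_{g,P}$, call one of its markings $0$, and add new markings $1,\dots,2g+2$. Multiply the class in Lemma 7 by $\pi^*\gamma$, and insert $a$ at every new marking. By (F3), the resulting correlator lies in $L$.

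Expand the products of the $b_{ij}$, and consider a term other than $\prod_{\{i,j\}\in\mathfrak p}\Delta_{ij}\cdot\pi^*\gamma$. Some new marking $e$ occurs in none of its factors. The term is therefore $\pi_e^*\alpha$, with $\alpha$ admissible and
$$\dim\alpha\le d+(2g+1)-(g+1)=d+g .$$
By (2.1) and Lemma 6(i), its correlator lies in $\partial_a\mathcal F_g$.

There remain $(2g+1)!!$ terms, one for each matching. Fix a matching and add its pairs one at a time, obtaining correlators $f_0=f,f_1,\dots,f_{g+1}$. The class defining $f_j$ is admissible, of dimension $\le d+j$. So Lemma 6(ii) gives $f_{j+1}\in\partial_{a\circ a}f_j+\mathcal F_j$. By induction,
$$f_{g+1}\in(\partial_{a\circ a})^{g+1}f+\mathcal F_g .$$
Sum over the matchings and divide by $(2g+1)!!$. ∎

### 4.4 Cauchy–Kovalevskaya form

Call a subspace $N\subset S$ *noncharacteristic at $p\in U$* if no hyperplane of $S$ containing $N$ is a subalgebra of $(S,\circ_p)$. A subspace that generates the algebra is noncharacteristic. This notion does not depend on $g$ or $d$.

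**Lemma 8.** Let $z_1,\dots,z_r$ be holomorphic coordinates on $U$. Suppose that $\partial_{z_1},\dots,\partial_{z_k}$ span a noncharacteristic subspace $N$ at $p$. Then, for some $j\geq 0$, the vector $w$ of all $z$-derivatives of $u$ of order $\le j$ satisfies
$$h\,\partial_{z_i}w=\sum_{m\le k}A_{im}\partial_{z_m}w+B_iw+c_i\qquad(i>k).\tag{4.3}$$
Here $h\in A$ satisfies $h(p)=1$, the matrices $A_{im},B_i$ have entries in $A$, and the vectors $c_i$ have entries in $L$.

*Proof.* The sum $\mathcal G=\bigoplus_{j\ge0}\mathcal F_j/\mathcal F_{j-1}$ is a graded module over the ring of symbols $A\otimes\operatorname{Sym}S$. It is generated by the entries of $u$. By Proposition 4,
$$(a\circ a)^{g+1}\mathcal G\subset a\,\mathcal G\qquad(a\in S).\tag{4.4}$$

Let $\mathfrak m\subset A$ be the ideal of $p$, and put
$$\bar{\mathcal G}=\mathcal G/(\mathfrak m,\partial_{z_1},\dots,\partial_{z_k})\mathcal G .$$
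This is a finitely generated graded module over $\operatorname{Sym}(S/N)$, the ring of polynomial functions on the annihilator of $N$ in $S^*$.

Let $\xi\ne0$ annihilate $N$. Its kernel is not a subalgebra. By polarization, there is $a$ with $\xi(a)=0$ and $\xi(a\circ_pa)\ne0$. By (4.4), the fibre of $\bar{\mathcal G}$ at $\xi$ vanishes. So $\bar{\mathcal G}$ is supported at the origin, and $\bar{\mathcal G}_{j+1}=0$ for large $j$.

For such $j$, the finitely generated $A$-module $Q=\mathcal G_{j+1}/\sum_{m\le k}\partial_{z_m}\mathcal G_j$ satisfies $Q=\mathfrak mQ$. By Nakayama's lemma it is killed by some $h\in1+\mathfrak m$. Thus
$$h\mathcal F_{j+1}\subset\sum_{m\le k}\partial_{z_m}\mathcal F_j+\mathcal F_j .$$
Since the entries of $w$ generate $\mathcal F_j/L$ over $A$, this gives (4.3). ∎

## 5. Proof of Theorem 2

We may assume $\dim Y<\dim S$. The genus-zero part converges along $S$, by hypothesis or by Lemma 3.

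Choose holomorphic coordinates $(x,y)$ on $S$ with $Y=\{y=0\}$. Norms below are Euclidean, and convexity refers to these coordinates. Choose $\rho>0$ and $0<\varepsilon\le1$ so that, with $U=\{|x|<2\rho,\ |y|<2\rho\}$:

1. all genus-zero correlators are holomorphic on $U$;
2. the restrictions to $Y$ of all correlators are holomorphic on $|x|<2\rho$;
3. for $p\in U$, no covector $\xi=(\xi_x,\xi_y)\ne0$ with $|\xi_x|\le\varepsilon|\xi_y|$ has a kernel that is a subalgebra for $\circ_p$.

Condition 3 can be arranged by compactness. The pairs $(p,[\xi])$ for which $\ker\xi$ is a subalgebra form a closed set. This set misses the compact set $\{p=0,\ \xi_x=0\}$, because $T_0Y$ generates.

Put $s_0=\varepsilon/(2\rho)$. For $0\le s\le s_0$, define the compact convex sets
$$Z_s=\{|x|\le\rho,\ \ |y|\le s(\rho^2-|x|^2)\}\subset U .$$
Let $\mathcal O(Z_s)$ be the ring of Taylor series at $0$ of functions holomorphic near $Z_s$. We show by induction on $g$ that every correlator lies in $\mathcal O(Z_{s_0})$. This proves the theorem, since $Z_{s_0}$ is a neighbourhood of $0$ that does not depend on $g$.

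Genus zero is condition 1. Let $g\ge1$, so that $L\subset\mathcal O(Z_{s_0})$ by induction. Fix $d$, and let $u$ be as in Lemma 5.

**Step 1: $u\in\mathcal O(Z_0)$.** Every $y$-derivative of $u$ is an $A$-combination of correlators. By condition 2, $u$ is a power series in $y$ whose coefficients are holomorphic on $|x|<2\rho$.

Let $p\in Z_0$. By condition 3, Lemma 8 applies at $p$ with $z=(x,y)$ and $N=T_pY$. Applying the identity theorem to each coefficient in $y$ shows that (4.3) also holds for the formal expansions at $p$. The functions $1/h$, $A_{im}$, $B_i$ and $c_i$ are holomorphic near $p$. By (CK1), $u$ converges near $p$. By compactness, it converges near $Z_0$.

**Step 2: continuation.** The set of $s$ with $u\in\mathcal O(Z_s)$ is an interval that contains $0$ and is open in $[0,s_0]$. Suppose it contains $[0,s)$ for some $0<s\le s_0$. We must show that it contains $s$.

We know that $u$ is holomorphic on the interior
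$$W=\{\phi<0\}\ \text{ of } Z_s,\qquad \phi=|y|+s|x|^2-s\rho^2 .$$
We extend $u$ across each boundary point $p=(x,y)$. If $y=0$, Step 1 does this.

If $y\ne0$, then $\phi$ is smooth near $p$, and
$$\xi=2\,\partial\phi(p)=2s\,\bar x\cdot dx+\frac{\bar y}{|y|}\cdot dy$$
satisfies $|\xi_x|\le\varepsilon|\xi_y|$. So $\ker\xi$ is noncharacteristic at $p$.

Make an affine change of $(x,y)$ to coordinates $z$ centred at $p$ with $dz_r=\xi$. Then $\phi=\operatorname{Re}z_r+O(|z|^2)$. Lemma 8, with $k=r-1$, gives a system for $w$ that holds on $W$. After division by $h$, it has the form (CK2) near $p$.

Take $q=(0,\dots,0,-\delta\sigma/2)$. On the polydisc of radius $\sigma$ about $q$ in the hyperplane $z_r=-\delta\sigma/2$, we have
$$\phi=-\delta\sigma/2+O(\sigma^2)<0$$
for small $\sigma$. So $w$ provides holomorphic Cauchy data there. By (CK2), the solution is holomorphic on the polydisc of radius $\delta\sigma$ about $q$, which contains $p$. It agrees with $w$ near $q$, and hence on the convex intersection of this polydisc with $W$.

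Thus $u$ extends to a small ball centred at each boundary point. If two such balls meet, their intersection meets the segment joining their centres. That segment lies in $Z_s=\overline W$, so the intersection meets $W$. The extensions therefore agree, and $u\in\mathcal O(Z_s)$.

We conclude that $u\in\mathcal O(Z_{s_0})$. Since $d$ was arbitrary, all genus-$g$ correlators with $n\ge1$ lie in $\mathcal O(Z_{s_0})$. Those with $n=0$ follow by integrating (2.1). ∎

## 6. Proof of Theorem 1

### 6.1 Adjoining a unit

**Lemma 9.** Every CohFT $\Omega$ on $H$ is the restriction of a unital CohFT $\tilde\Omega$ on $H\oplus\mathbb C\mathbf 1\oplus\mathbb C\mathbf 1^*$. If $\Omega$ is convergent, so is $\tilde\Omega$.

*Proof.* Let $\mathbf 1,\mathbf 1^*$ be even, isotropic and orthogonal to $H$, with $\eta(\mathbf 1,\mathbf 1^*)=1$. Let $\chi$ be the contraction of the extended form with its inverse.

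Insert vectors of $H$ at $k$ markings, and $\mathbf 1$ or $\mathbf 1^*$ at the others. If no $\mathbf 1^*$ occurs, define
$$\tilde\Omega=\begin{cases}\pi^*\Omega_{g,k}(v)&2g-2+k>0,\\ \eta(v_1,v_2)&(g,k)=(0,2),\\ \chi&(g,k)=(1,0),\\ 0&g=0,\ k\le1.\end{cases}$$
If some $\mathbf 1^*$ occurs, put $\tilde\Omega=1$ when $(g,k)=(0,0)$ and $\mathbf 1^*$ occurs exactly once, and $\tilde\Omega=0$ otherwise. Equivariance and the unit axiom are immediate.

Consider a separating node whose sides have types $(g_i,k_i)$, not counting the node.

- If some marking carries $\mathbf 1^*$, both sides of the gluing axiom vanish unless it is the only one and both types are $(0,0)$. In that case both equal $1$. Assume from now on that no marking carries $\mathbf 1^*$.
- A side of type $(0,0)$ has the effect of inserting $\mathbf 1$ on the other side, as required.
- If neither type is $(0,0)$, only the part of $\eta^{-1}$ in $H\otimes H$ contributes. A side of type $(0,1)$ then passes its vector to the other side, as required. If there is no such side, the axiom is the pullback of the axiom for $\Omega$.

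Now consider a nonseparating node. Both sides vanish if a marking carries $\mathbf 1^*$. Otherwise, for $(g,k)=(1,0)$, the axiom is the definition of $\chi$. In the remaining cases only $H\otimes H$ contributes, and the axiom is again pulled back from $\Omega$.

It remains to prove convergence. By (2.2), terms with $\mathbf 1$ or $\mathbf 1^*$ at a forgotten marking push forward to zero. So the shift depends only on $t\in H_0$.

Shifted classes with an insertion $\mathbf 1^*$ are constant. By (2.2), each of the others is a pullback of $\Omega^t_{g,k}$, of $\tilde\Omega^t_{0,3}(\cdot\otimes\cdot\otimes\mathbf 1)$, or of $\tilde\Omega^t_{1,1}(\mathbf 1)$. The last two are constant in top degree, because pullbacks integrate to zero. The degree-zero part of the last one equals $\chi$, by the gluing axiom. ∎

### 6.2 Parts (a) and (b)

The correlators of $\Omega'\otimes\Omega''$ are restrictions of those of $\tilde\Omega'\otimes\tilde\Omega''$. So we may assume that both factors are unital.

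Put $\Omega=\Omega'\otimes\Omega''$. We claim that
$$\Omega^{\,t'\otimes\mathbf 1+\mathbf 1\otimes t''}=(\Omega')^{t'}\otimes(\Omega'')^{t''}.\tag{6.1}$$
In genus zero this identity is due to Kaufmann [K].

Expand the left side. Consider a term with $t'\otimes\mathbf 1$ at a set $I$ of forgotten markings and $\mathbf 1\otimes t''$ at the complementary set $J$. By the unit axiom it is $\pi_{I*}\pi_{J*}(\pi_J^*\alpha\cdot\pi_I^*\beta)$, where
$$\alpha=\Omega'(v'\otimes t'^{\otimes I}),\qquad \beta=\Omega''(v''\otimes t''^{\otimes J}).$$
By the projection formula and (2.2), this equals $\pi_{I*}\alpha\cdot\pi_{J*}\beta$. Summing gives (6.1).

Hence $\Omega$ converges along $Y=H'_0\otimes\mathbf 1+\mathbf 1\otimes H''_0$.

We have $(a\otimes\mathbf 1)\circ_0(\mathbf 1\otimes b)=a\otimes b$. So $Y$ and the odd part of $H'\otimes H''$ generate the whole algebra, and Lemma 3 gives (a).

Now let $S=H'_0\otimes H''_0$. By (F1), the genus-zero classes of each factor vanish when exactly one insertion is odd. Hence $S$ is closed. It is generated by $Y$, and the genus-zero part converges along it by (a). Theorem 2 gives (b). If one factor is purely even, $S$ is the whole even part of $H'\otimes H''$. ∎

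### 6.3 Part (c)

Holomorphic $n$-forms on $\overline M_{1,n}$ correspond to cusp forms of weight $n+1$ for $\mathrm{SL}_2(\mathbb Z)$, and $S_n$ acts on them by the sign character (see [FP, §2] and the appendix of [PZ]). For each $n\equiv11\pmod{12}$, choose such a form $\omega_n\ne0$. It restricts to zero on every boundary divisor, for dimension reasons. Also $\int\omega_n\wedge\bar\omega_n\ne0$.

Choose nonzero linear forms $\lambda'$ on $H'$ and $\lambda''$ on $H''$ that vanish on the even parts. For these $n$, and constants $c_n$, put
$$\Omega'_{1,n}(v_1\otimes\dots\otimes v_n)=\prod_i\lambda'(v_i)\cdot\omega_n,\qquad \Omega''_{1,n}(v_1\otimes\dots\otimes v_n)=c_n\prod_i\lambda''(v_i)\cdot\bar\omega_n .$$
Let all other classes be zero. These maps are even and equivariant.

In genus at most one, both sides of every gluing axiom vanish. In higher genus, each contraction is either trivially zero or contains a factor $\eta^{-1}(\lambda,\lambda)$ with $\lambda=\lambda'$ or $\lambda''$. This factor vanishes because $\eta$ is skew on odd vectors. So both families are CohFTs.

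Their shifts do not depend on $t$, since $\lambda'$ and $\lambda''$ kill even vectors. So both theories are convergent. In fact all their primary correlators vanish.

Choose odd vectors $v',v''$ with $\lambda'(v')=\lambda''(v'')=1$. Then $a=v'\otimes v''$ is even, and in the tensor product
$$\langle1;a\rangle_1\big|_{t=sa}=\sum_{n\equiv 11\ (12)}\pm\,c_n\Big(\int\omega_n\wedge\bar\omega_n\Big)\frac{s^{n-1}}{(n-1)!}.$$
For $c_n=(n!)^2/\int\omega_n\wedge\bar\omega_n$, this series has radius of convergence zero. ∎

Applying Lemma 9 to these theories gives unital counterexamples as well.

## 7. Consequences

In this section $G=\infty$.

### 7.1 The global tensor product

Let $M$ be a purely even analytic Frobenius manifold with flat identity. An *all-genus extension* of $M$ is a holomorphic family of unital CohFTs $\Omega|_p$ on the spaces $T_pM$, with two properties:

- the genus-zero part of $\Omega|_p$ is the germ of $M$ at $p$;
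- the Taylor series of the family in flat coordinates at $p$ is $(\Omega|_p)^t$.

Suppose that the flat identities of $M'$ and $M''$ are factorizable, meaning that each splits off as a Cartesian factor $\mathbb C$. Kaufmann [K, §3] constructs a Frobenius manifold $M$ and a map $\tau:M'\times M''\to M$. The germ of $M$ at $\tau(p,q)$ is identified with the tensor product of the germs at $p$ and $q$. In flat coordinates, $\tau$ is $(t',t'')\mapsto t'\otimes\mathbf 1+\mathbf 1\otimes t''$. It is a projection with fibre $\mathbb C$ followed by an embedding.

**Corollary 10.** Let $\Omega',\Omega''$ be all-genus extensions of $M',M''$. Then a neighbourhood of the image of $\tau$ carries an all-genus extension with $\Omega|_{\tau(p,q)}=\Omega'|_p\otimes\Omega''|_q$. Its germ along the image is unique.

*Proof.* By Theorem 1(b), the shift of $\Omega'|_p\otimes\Omega''|_q$ defines an all-genus extension near $\tau(p,q)$. It is the only germ with the prescribed value.

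By (6.1), this germ induces the corresponding germs at the images of nearby points. The fibres of $\tau$ are connected, so the germs form a section, over the image of $\tau$, of the sheaf of all-genus extensions. A section of a sheaf over a submanifold extends to a neighbourhood. ∎

### 7.2 Homogeneous theories

Let $\Omega$ be homogeneous with Euler field $E$, an affine vector field on $H_0$ (see [Te]). We use only that homogeneity has the form
$$E\,\Omega^t_{g,n}=R_{g,n}\Omega^t_{g,n},$$
where $R_{g,n}$ is a constant operator on $H^*(\overline M_{g,n})\otimes(H^*)^{\otimes n}$.

**Corollary 11.** A unital homogeneous CohFT is convergent if $\mathbf 1$ and $E(0)$ generate $(H_0,\circ_0)$.

The operator $E(0)\circ_0$ may have nontrivial Jordan blocks, and $H_1$ is arbitrary.

*Proof.* By (2.2), $\partial_{\mathbf 1}\Omega^t=0$. If $E(0)\in\mathbb C\mathbf 1$, then $H_0=\mathbb C\mathbf 1$ and we are done.

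Otherwise let $\varphi_s$ be the flow of $E$, and let $Y$ be the surface $(s,s')\mapsto\varphi_s(0)+s'\mathbf 1$. On $Y$ we have $\Omega^t_{g,n}=e^{sR_{g,n}}\Omega_{g,n}$, which is entire. Apply Theorem 2 with $S=H_0$. ∎

### 7.3 Fano varieties

**Corollary 12.** Let $V$ be a smooth Fano variety whose even cohomology is generated by $H^2(V)$. Fix a homogeneous basis $\phi_i$ of $H^*(V)$. There are constants $C_g$, and a constant $C$ independent of $g$, such that for $2g-2+n>0$ the primary Gromov–Witten invariants satisfy
$$\big|\langle\phi_{i_1},\dots,\phi_{i_n}\rangle_{g,\beta}\big|\le C_g\,n!\,C^{\,n+c_1\cdot\beta}.$$
Here curve classes $\beta$ are taken modulo torsion.

By the Lefschetz theorems, this covers all Fano threefolds and all odd-dimensional Fano complete intersections in projective space. Those with odd cohomology, such as the cubic threefold, are neither semisimple [HMT] nor GKM. So they are not covered by [CI] or [I2]. For these varieties the corollary proves, in every genus, the primary case of the bound conjectured by Zinger. He proved it for complete intersections in genus zero [Z]. We do not treat descendants.

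*Proof.* Let $I_{g,n,\beta}$ be the Gromov–Witten classes [KM, B]. For $\zeta\in H^2(V)$, put
$$\Omega^{[\zeta]}_{g,n}=\sum_\beta e^{\zeta\cdot\beta}I_{g,n,\beta}.$$
Since $V$ is Fano, the dimension axiom makes this sum finite. It defines a unital CohFT. By the divisor axiom, its shift by $t\in H^2$ is $\Omega^{[\zeta+t]}$. So it converges along $Y=H^0\oplus H^2$.

Take $\zeta=-sc_1+\sqrt{-1}\,\vartheta$, with $\vartheta$ in the compact torus $H^2(V,\mathbb R)/2\pi H^2(V,\mathbb Z)$. As $s\to\infty$, the product of $\Omega^{[\zeta]}$ tends to the cup product, uniformly in $\vartheta$. Fix $s$ so large that $Y$ generates the even part for every $\vartheta$. By Theorem 2, each of these theories is convergent.

Apply (F2) and the Cauchy estimates near each such $\zeta$, and then use compactness of the torus. This gives
$$\Big|\sum_\beta e^{-sc_1\cdot\beta+\sqrt{-1}\,\vartheta\cdot\beta}\langle\phi_{i_1},\dots,\phi_{i_n}\rangle_{g,\beta}\Big|\le C_g\,n!\,r^{-n}$$
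for all $\vartheta$, with $r>0$ independent of $g$. Take Fourier coefficients, and put $C=\max(r^{-1},e^s)$. ∎
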